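\documentclass{amsart}
\usepackage{amsmath, amssymb, enumerate, esint, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb{G}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Uniform bi-Lipschitz decompositions]{Uniform bi-Lipschitz decompositions of maps from PI spaces to Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Lipschitz map from a subset of an Ahlfors regular PI space into a Carnot group splits into a bounded number of uniformly bi-Lipschitz pieces and a set whose image has small Hausdorff content. The bounds depend neither on the map nor on the subset. This extends the theorems of Jones and Li to all Ahlfors regular PI domains, and answers the strongest of four questions posed by David and Kinneberg. We also show that, outside a Carleson set of locations and scales, a David--Semmes regular map is close to a bi-Lipschitz map onto a coset of a Carnot subgroup.
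\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a Lipschitz mapping defined on a subset of a $Q$-dimensional metric space, and suppose that its image is large in the $Q$-dimensional sense. Then $f$ cannot compress its domain everywhere, and one hopes that it is somewhere bi-Lipschitz. David and Kinneberg \cite{DK} sort this hope into four questions of increasing strength.
\begin{enumerate}[\normalfont (i)]
\item Is some tangent of $f$ bi-Lipschitz?
\item Does this happen on a set of positive measure?
\item Is $f$ itself bi-Lipschitz on a set of positive measure?
\item Can the measure of that set and the bi-Lipschitz constant be controlled by the size of the image, uniformly in $f$?
\end{enumerate}

This paper concerns the last question, which is the one needed in the theory of singular integrals and uniform rectifiability. It was answered for maps between Euclidean spaces by David \cite{Da88} and Jones \cite{Jo88}, for uniformly rectifiable domains by David and Semmes \cite{DS93}, and for Euclidean domains and metric targets by Schul \cite{Sc09}. Meyerson \cite{Me13} and Li \cite{Li15} treated maps between Carnot groups, and G.~C.~David \cite{GCD16} treated certain metric manifolds. In each of these results the domain is modeled on a known space or has the topology of a manifold.

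We assume only that the domain is an Ahlfors regular PI space. Some restriction on the target is then necessary. Question (iii) has a negative answer for a self-map of a Laakso space (see \cite[Section 1]{DK}), and even for a map defined on the Heisenberg group \cite{LLR}; see also \cite{LS}. Semmes \cite[Conjecture 5.3]{Se01} conjectured that it has a positive answer when the target is a Carnot group. For such targets, David and Kinneberg answered (i) and (ii). They also answered (iii) when the target is Euclidean, or when the tangent measures of the image have connected support. Related results, for targets of dimension exactly $Q$, are in \cite{BL, ALM}. These results concern tangents and almost everywhere statements, and give no bounds.

\subsection{The quantitative question and the main results}
By the \emph{data} we mean the target group $\G$, the dimension $Q$, and the constants and exponent in the Ahlfors regularity and Poincar\'e inequality of $X$. We write $\HH^Q_\infty$ for Hausdorff content.

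\begin{theorem}\label{mainthm}
Let $X$ be an Ahlfors $Q$-regular PI space, $\G$ a sub-Riemannian Carnot group, and $\alpha>0$. There is an integer $M$, depending only on $\alpha$ and the data, with the following property.

Let $0<r_0\le\diam X$, let $A\subset\overline B(x_0,r_0)$ be any set, and let $f\colon A\to\G$ be $1$-Lipschitz. Then there are sets $F_1,\dots,F_M\subset A$ such that $f$ is $M$-bi-Lipschitz on each $F_i$ and
$$\HH^Q_\infty\big(f(A\setminus(F_1\cup\dots\cup F_M))\big)\le\alpha r_0^Q.$$
\end{theorem}

If $\HH^Q_\infty(f(A))\ge2\alpha r_0^Q$, then some $F_i$ has measure at least $\alpha r_0^Q/M$. Thus the answer to question (iv) is ``yes''. Letting $\alpha\to0$ gives the qualitative statement (iii) as well. Since Lipschitz maps into $\G$ need not extend, it matters that $A$ is arbitrary.

Theorem \ref{mainthm} comes from an analysis of regular mappings. Following \cite{DS97}, call a $1$-Lipschitz map \emph{$C_0$-regular} if the preimage of every ball of radius $r$ can be covered by $C_0$ balls of radius $r$. A subset of $X\times(0,\infty)$ is a \emph{Carleson set} if, for every ball $B(x_0,r_0)$, its intersection with $B(x_0,r_0)\times(0,r_0)$ has outer measure at most $Cr_0^Q$ for $d\HH^Q\,dr/r$.

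\begin{theorem}\label{regthm}
Let $X$ and $\G$ be as above, let $A\subset X$ be closed, and let $f\colon A\to\G$ be $C_0$-regular. There is $L$, depending only on $C_0$ and the data, such that for each $\alpha>0$ the following hold for all $(x,r)\in A\times(0,\diam X)$ outside a Carleson set.
\begin{enumerate}[\normalfont (i)]
\item $d_{cc}(f(y),f(z))\ge L^{-1}d(y,z)-\alpha r$ for all $y,z\in A\cap B(x,r)$.
\item There is a Carnot subgroup $\H\subset\G$ of Hausdorff dimension $Q$ such that $f(A\cap B(x,r))$ lies within distance $\alpha r$ of $f(x)\H$, and $f(x)\H\cap B(f(x),r/L)$ lies within distance $\alpha r$ of $f(A\cap B(x,r))$.
\end{enumerate}
The Carleson constant depends only on $\alpha$, $C_0$ and the data.
\end{theorem}

Applying this to an inclusion map gives a Carnot counterpart of Azzam's theorem \cite{Az} on Poincar\'e inequalities and uniform rectifiability.

\begin{corollary}
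Let $X\subset\G$ be an Ahlfors $Q$-regular PI space in the restricted metric. Then $X$ satisfies the bilateral weak geometric lemma with respect to Carnot subgroups. That is, for each $\alpha>0$ and all $(x,r)$ outside a Carleson set, there is a Carnot subgroup $\H$ of dimension $Q$ such that, inside $B(x,r)$, each of $X$ and $x\H$ lies within distance $\alpha r$ of the other.
\end{corollary}

The subgroup $\H$ cannot be read off from tangents, as it may change with the scale. For example, the product of the Riemannian Heisenberg group with a circle is an Ahlfors $4$-regular PI space that resembles $\mathbb R^4$ at small scales and the Heisenberg group at large ones. Nor can one reduce to a target of dimension $Q$, since Lipschitz projections onto $\H$ need not exist \cite[Section 6]{DK}.

Our approach is to count mass. We attach a bounded density to the sheet of $X$ through a given point at a given scale. As the scale decreases, this density drops by a definite amount whenever another sheet splits off. Where $X$ has a single sheet, its change is an antisymmetric flux, which integrates to zero, plus an error that is \emph{quadratic} in the deviation from flatness. A square function estimate makes these errors summable, so sheets can split off only rarely.

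Several ingredients are borrowed. The passage from a Carleson estimate to bi-Lipschitz pieces is the scheme of \cite{Jo88, DS93}, and the reduction to regular maps follows \cite[Chapter 12]{DS97}. Section \ref{fieldsec} uses a dual form of the energy increment argument of Cheeger \cite{Ch99, Ch12}; see also \cite{Hy}. Lemma \ref{flat} is a variant of the splitting arguments in \cite{DK, DE}. The square function estimate is in the spirit of Dorronsoro \cite{Do} and of Tolsa's $\alpha$-numbers \cite{To}. That quadratic errors govern volume in Carnot groups is suggested by Kozhevnikov's work on vertical curves \cite{Ko}. Two steps use compactness, so our constants are not explicit.

Section \ref{backsec} contains background and states the main estimate, Proposition \ref{key}. In Section \ref{fieldsec} we build vector fields with small divergence, and in Section \ref{flatsec} we use them to show that regular maps are usually flat. Section \ref{squaresec} proves the square function estimate and Section \ref{densitysec} proves Proposition \ref{key}. The two theorems are deduced in Section \ref{piecesec}.

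\section{Background}\label{backsec}

\subsection{PI spaces}
Throughout, $X$ is complete and $\mu=\HH^Q$ satisfies $\mu(B(x,r))\approx r^Q$ for $r\le\diam X$. There are $p\in(1,\infty)$ and $C,\lambda_0\ge1$ such that
$$\fint_B|h-h_B|\,d\mu\le Cr\Big(\fint_{\lambda_0B}(\Lip h)^p\,d\mu\Big)^{1/p}$$
for all Lipschitz functions $h$ and balls $B$ of radius $r$. Here $\Lip h$ is the pointwise Lipschitz constant. Assuming $p>1$ loses nothing, by H\"older's inequality. Let $q=p/(p-1)$.

We use two facts from \cite{Ch99}. First, any $x,y\in X$ are joined by a curve of length at most $C_Xd(x,y)$, with $C_X$ depending only on the data. Second, there is a measurable bundle $T^*X$ of finite-dimensional normed spaces in which Lipschitz functions have differentials. The map $h\mapsto dh$ is linear, and $|dh(y)|=\Lip h(y)$ at the points of differentiability of $h$, which have full measure. A \emph{vector field} $b$ is a measurable section of the dual bundle, and we write $b(h)=\la b,dh\ra$. The $L^q$ vector fields form the dual of the space of $L^p$ sections of $T^*X$.

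\subsection{Cubes}
Put $r_j=2^{-j}$ and $\mu_j=r_j^{-Q}\mu$, and assume $\diam X\ge1/4$. By \cite[Theorem 11]{Chr}, after repeating generations, there are families $\D_j$, $j\ge0$, of disjoint open sets called \emph{cubes of level $j$}. Each family covers almost all of $X$, and each cube of level $j+1$ lies in a cube of level $j$. Each $J\in\D_j$ has diameter at most $r_j/4$, contains a ball $B(z_J,cr_j)$, and satisfies
\begin{equation}\label{smallbd}
\mu\{y\in J:\dist(y,X\setminus J)\le tr_j\}\le Ct^\eta\mu(J)\qquad(t>0).
\end{equation}
Here $c,C,\eta>0$ depend only on the data. Cubes of different levels are regarded as distinct. We write $\hat J$ for the parent of $J$, and $J_j(y)$ for the cube of level $j$ containing $y$. We ignore the null set where some $J_j(y)$ is undefined.

\subsection{Carnot groups}
We identify $\G$ with its Lie algebra $V_1\oplus\dots\oplus V_s$ by the exponential map, so that $g^{-1}=-g$. Fix a Euclidean norm $|\cdot|$ for which the layers are orthogonal, and put $\|g\|=d_{cc}(0,g)$. Balls $B(g,r)$ refer to $d_{cc}$. The dilations are $\delta_t$, the horizontal projection is $\pi\colon\G\to V_1$, and $\nabla$ is the left-invariant horizontal gradient.

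A \emph{Carnot subgroup} is the subgroup $\H$ generated by a subspace $V\subset V_1$. Its Hausdorff dimension is $\sum_ll\dim(\H\cap V_l)$. By uniqueness of horizontal lifts, a Lipschitz curve that starts at $0$ and projects into $V$ stays in $\H$.

Call a self-map of a graded vector space \emph{triangular} if its $l$th layer is $\pm u_l$ plus a polynomial in $u_1,\dots,u_{l-1}$. Such a map is a measure-preserving diffeomorphism. Its inverse is polynomial and depends smoothly on the coefficients. We will use constantly that the $l$th layer of $gg'$ is $g_l+g'_l$ plus a polynomial in the lower layers.

\subsection{Regular mappings}\label{standing}
Until the end of Section \ref{densitysec}, $A\subset\overline B(x_0,1/2)$ is compact and non-empty, and $f\colon A\to\G$ is $C_0$-regular. Constants $C,c$ depend only on $C_0$ and the data.

Given $L$, a pair $y,z\in A$ is \emph{collapsed} if $d_{cc}(f(y),f(z))<d(y,z)/L$. Its \emph{level} is the integer $l\ge0$ with $r_{l+1}<d(y,z)\le r_l$. Let $Y_l$ be the open $r_l$-neighborhood of the set of points belonging to collapsed pairs of level $l$.

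\begin{prop}\label{key}
There are $L$ and $C$, depending only on $C_0$ and the data, such that $\sum_{l\ge0}\mu(Y_l)\le C$.
\end{prop}

Let $\rho(y)=\dist(y,A)$ and $U_j=\{\rho\le r_j\}$. Choose a nearest point $\bar y\in A$ to $y$, in a Borel way, and put
$$\bar f(y)=f(\bar y),\qquad N_j(x,y)=\delta_{1/r_j}\big(\bar f(x)^{-1}\bar f(y)\big).$$
Then $N_j(x,z)=N_j(x,y)N_j(y,z)$ and
$$r_j\|N_j(y,z)\|\le d(y,z)+\rho(y)+\rho(z).$$

Let $E$ be the Whitney extension operator from $A$ to $X$. Off $A$ it is given by $Eh=\sum_i\chi_ih(x_i)$, where $\{\chi_i\}$ is a partition of unity of bounded overlap and $x_i\in A$. On the support of $\chi_i$ one has $d(y,x_i)\le C\rho(y)$ and $\Lip\chi_i(y)\le C/\rho(y)$. The operator $E$ increases Lipschitz constants by a bounded factor. Put $\phi=E(\pi\circ f)$.

\begin{lemma}\label{chain}
Let $\Phi\in C_c^\infty(B(0,R))$ have $C^2$ norm at most $1$. Put $h=\Phi(N_j(x,\cdot))$ and $H=\nabla\Phi(N_j(x,\cdot))$. Then $Eh$ and $EH$ are bounded by $C_R$ and are $C_R/r_j$-Lipschitz. Moreover, almost everywhere,
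$$|Eh-h|+|EH-H|+|r_j\,d(Eh)-H\cdot d\phi|\le C_R\,\rho/r_j.$$
\end{lemma}

\begin{proof}
On $A$, the functions $h$ and $H$ are bounded and $C_R/r_j$-Lipschitz. This gives everything but the bound on the last term. Integration along a geodesic shows that
$$|\Phi(gg')-\Phi(g)-\nabla\Phi(g)\cdot\pi(g')|\le C_R\|g'\|^2.$$
Fix $y$, and let $h'=r_jh-H(y)\cdot(\pi\circ f)$ on $A$. Then $|h'(z)-h'(\bar y)|\le C_Rd(z,\bar y)^2/r_j$ for $z\in A$. Hence $\Lip(Eh')(y)\le C_R\rho(y)/r_j$, whether or not $y\in A$.
\end{proof}

\section{Vector fields with small divergence}\label{fieldsec}

In this section we show that, at most locations and scales, the image of $\mu$ is almost invariant under a family of left-invariant vector fields on $\G$ that generates at least $Q$ dimensions. We consider only cubes lying in those cubes of level $0$ that meet $B(x_0,3)$. Their union has measure at most $C$.

\subsection{The construction}
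A vector field $b\in L^q(J)$ is \emph{admissible} on $J\in\D_j$ if
$$\Big|\int b(h)\,d\mu\Big|\le r_j^{-1}\int|h|\,d\mu$$
for all Lipschitz $h$ supported in $J$. Admissibility passes to subcubes.

Let $\e_0\in(0,1)$, and let $\Lambda$ be a finite $\e_0$-dense subset of the unit sphere of $V_1$. For $\lambda\in\Lambda$ put
$$m^\lambda_J(b)=\fint_J\big(\lambda\cdot b(\phi)-|b|^q\big)\,d\mu,\qquad e^\lambda_J=\sup\{m_J^\lambda(b):b\text{ admissible on }J\}.$$
Since $\phi$ is $C$-Lipschitz, $0\le e_J^\lambda\le C$.

We define admissible fields $b_J^\lambda$ from the top down. If $m_J^\lambda(b^\lambda_{\hat J})\ge e_J^\lambda-2\e_0$, let $b_J^\lambda$ be the restriction of $b^\lambda_{\hat J}$ to $J$. Otherwise, or if $J$ has level $0$, choose $b_J^\lambda$ with $m_J^\lambda(b_J^\lambda)\ge e_J^\lambda-\e_0$, and call $J$ \emph{renewed}. Let
$$\tau_J^\lambda=\fint_Jb_J^\lambda(\phi)\,d\mu\in V_1,\qquad\tau_J=(\tau_J^\lambda)_{\lambda\in\Lambda},\qquad\tau_j(y)=\tau_{J_j(y)}.$$
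We always have $m_J^\lambda(b_J^\lambda)\ge e_J^\lambda-2\e_0\ge-2$. Hence, with $C_1$ independent of $\e_0$,
\begin{equation}\label{fieldbounds}
\fint_J|b_J^\lambda|^q\,d\mu\le C_1,\qquad|\tau_J^\lambda|\le C_1,\qquad e_J^\lambda\le\lambda\cdot\tau_J^\lambda+2\e_0.
\end{equation}
For fixed $\lambda$, the sum $\sum_{J\in\D_j}\mu(J)m_J^\lambda(b_J^\lambda)$ is bounded and non-decreasing in $j$. Each renewal of $b^\lambda$ on a cube $J$ of positive level increases it by at least $\e_0\mu(J)$. Therefore
\begin{equation}\label{renewed}
\sum_{J\text{ renewed}}\mu(J)\le C(\e_0).
\end{equation}

\subsection{Non-degeneracy}
A \emph{word} is a string $w=\lambda_1\cdots\lambda_l$ of elements of $\Lambda$, of length $|w|=l\le s$. For $\tau\in V_1^\Lambda$ put $\tau_w=[\tau^{\lambda_1},[\tau^{\lambda_2},\dots,\tau^{\lambda_l}]]\in V_l$. These vectors span the Lie algebra generated by the $\tau^\lambda$. Call $\tau$ \emph{non-degenerate} if each $|\tau^\lambda|\le C_1$ and there is a set $W$ of words with
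$$\sum_{w\in W}|w|\ge Q\qquad\text{and}\qquad\Big|\bigwedge_{w\in W}\tau_w\Big|\ge\e_0.$$

\begin{lemma}\label{nondeg}
If $\e_0$ is small enough, depending only on $C_0$ and the data, then $\tau_J$ is non-degenerate whenever $J\in\D_j$ and $\rho\le\e_0r_j$ on $J$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples, with the same data and $C_0$, along which $\e_0\to0$. Rescale and translate so that $r_j=1$ and $\bar f(z_J)=0$. Along a subsequence, the sets $\{\tau_J^\lambda:\lambda\in\Lambda\}$ converge in the Hausdorff sense to a compact set $\mathcal K$. Let $V$ be the span of $\mathcal K$, and $\H$ the Carnot subgroup generated by $V$.

Fix a unit vector $\lambda^*\perp V$ in $V_1$, and choose $\lambda\in\Lambda$ tending to $\lambda^*$. Then $e_J^\lambda\to0$ by \eqref{fieldbounds}. Let $B=B(z_J,c/\lambda_0)$, so that $\lambda_0B\subset J$. Let $\psi$ be obtained from $\frac12\operatorname{sgn}(\lambda\cdot(\phi-\phi_B))$ by subtracting its mean on $B$ and extending by zero off $B$. The Poincar\'e inequality gives $|\int h\psi\,d\mu|\le C\|dh\|_{L^p(J)}$ for all Lipschitz $h$. By the Hahn--Banach theorem, there is a field $b$ with
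$$\|b\|_{L^q(J)}\le C,\qquad\int_Jb(h)\,d\mu=\int h\psi\,d\mu\quad\text{for all Lipschitz }h.$$
Since $|\psi|\le1$, the field $tb$ is admissible for $0\le t\le1$. Thus
$$e_J^\lambda\ge ct\int_B|\lambda\cdot(\phi-\phi_B)|\,d\mu-Ct^q.$$
As $q>1$, the integral tends to zero. Since $\phi$ is $C$-Lipschitz and $|\phi-\pi\circ\bar f|\le C\rho$, we conclude that $\dist(\pi\circ\bar f,V)\to0$ uniformly on $\frac12B$.

Let $B'=(4C_X)^{-1}B$ and $y\in B'$. Join $z_J$ to $y$ by a curve of bounded length in $\frac12B$. Sample it at spacing $\e_0$, and join the consecutive images under $\bar f$ by geodesics. This gives a curve of bounded length from $0$ to $\bar f(y)$ whose projection is uniformly close to $V$. Any limit of such curves lies in $\H$. So for each $t>0$, the set $\bar f(B')$ eventually lies within distance $t$ of a fixed bounded part of $\H$.

By regularity of $f$, the ball $B'$ is then covered by $C_\H t^{-\dim\H}$ balls of radius $3t$, where $\dim$ denotes Hausdorff dimension. Letting $t\to0$ gives $\dim\H\ge Q$. Now choose a basis of $\H$ consisting of iterated brackets of elements of $\mathcal K$. Their lengths add up to $\dim\H$. The nearby brackets of the $\tau_J^\lambda$ have wedge product bounded away from zero, which is a contradiction.
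\end{proof}

We fix such an $\e_0$. For a non-degenerate $\tau^0$, with its set of words $W$, let $\fh$ be the span of $\{\tau^0_w:w\in W\}$. Let $\fn=\fh^\perp$, and let $P$ be the orthogonal projection onto $\fh$. Both subspaces are graded.

By compactness, there is $\e_1>0$, independent of $\tau^0$, such that $\{P\tau_w:w\in W\}$ is a basis of $\fh$ whenever $|\tau-\tau^0|\le4\e_1$. We call the ball $\{|\tau-\tau^0|\le3\e_1\}$, together with $W$, $\fh$, $\fn$ and $P$, a \emph{chart}. Fix finitely many charts whose centers are $\e_1$-dense in the non-degenerate set.

\subsection{Regimes}
Working from the top down, declare a cube $J$ to be a \emph{top} if it is renewed, or if $|\tau_J-\tau_T|>\e_1$, where $T$ is its nearest strict ancestor that is a top. The \emph{regime} $\mathcal S(T)$ of a top $T$ consists of $T$ and those descendants that are reached without meeting another top. On a regime the fields $b_J^\lambda$ are restrictions of $b_T^\lambda$.

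If some $\tau_J$ in a regime is non-degenerate, then all of them lie in one chart. We assign such a chart to the regime. Put
$$\omega_i(y)=\begin{cases}1&\text{if }J_i(y)\text{ is a top},\\|\tau_i(y)-\tau_{i-1}(y)|&\text{otherwise}.\end{cases}$$

\begin{lemma}\label{omega}
We have $\sum_i\|\omega_i\|_{L^2}^2\le C$. In particular, $\sum_{T\text{ top}}\mu(T)\le C$.
\end{lemma}

\begin{proof}
Let $\tau'_J=(\fint_Jb^\lambda_{\hat J}(\phi)\,d\mu)_\lambda$. This is bounded, and equals $\tau_J$ unless $J$ is renewed. For a cube $I$, let $\Delta_I$ be the function equal to $\tau'_J-\tau_I$ on each child $J$ of $I$, and to zero elsewhere. It has mean zero, and
$$\|\Delta_I\|_{L^2}^2=\sum_{\hat J=I}\mu(J)|\tau_J'|^2-\mu(I)|\tau_I|^2.$$
Telescoping and \eqref{renewed} give $\sum_I\|\Delta_I\|_{L^2}^2\le C$.

It remains to count the tops $J$ that are not renewed. If $\hat J\in\mathcal S(T)$, then $\sum_{I\in\mathcal S(T)}\Delta_I=\tau_J-\tau_T$ on $J$, and this has norm greater than $\e_1$. For a fixed $T$ these cubes $J$ are disjoint. By orthogonality, their total measure is at most $\e_1^{-2}\sum_{I\in\mathcal S(T)}\|\Delta_I\|_{L^2}^2$. Now sum over $T$.
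\end{proof}

Let $R\ge1$ be a constant, to be fixed in subsection \ref{sheets} in terms of $C_0$ and the data. Let $j_*$ be the least integer with $8Rr_{j_*}\le1$. For $j\ge j_*$ and $x\in U_j$ define
\begin{align*}
D_j(y)&=\sum_{i\ge0}2^{-|i-j|}\omega_i(y)+\sum_{i\le j}\omega_i(y)\,\mathbf 1\{\dist(y,X\setminus J_i(y))\le8Rr_j\},\\
G_j(y)&=\Big(1+\sum_\lambda|b^\lambda_{J_j(y)}(y)|\Big)\frac{\rho(y)}{r_j}\,\mathbf 1\{\rho(y)\le8Rr_j\},\\
a_j(x)&=\int_{B(x,4Rr_j)}(D_j+G_j)\,d\mu_j.
\end{align*}

\begin{lemma}\label{asum}
We have $\sum_{j\ge j_*}\int_{U_j}a_j^2\,d\mu\le C$.
\end{lemma}

\begin{proof}
The function $\omega_i$ is constant on cubes of level $i$. So by \eqref{smallbd}, the $i$th term of the second sum in $D_j$ has $L^2$ norm at most $C2^{-\eta(j-i)/2}\|\omega_i\|_{L^2}$. Young's inequality and Lemma \ref{omega} give $\sum_j\|D_j\|_{L^2}^2\le C$.

The averages of $G_j$ over the balls $B(x,4Rr_j)$ are bounded, by \eqref{fieldbounds}. Summing a geometric series within each regime gives
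$$\sum_j\|G_j\|_{L^1}\le C\sum_{T\text{ top}}\int_T\Big(1+\sum_\lambda|b_T^\lambda|\Big)d\mu\le C.$$
Since averaging over balls of a fixed radius is bounded on $L^1$ and $L^2$, the lemma follows.
\end{proof}

Three parameters remain: a large integer $n$, a small $\sigma>0$, and a much smaller $\e\in(0,\sigma)$. They are chosen in that order, and any dependence of constants on them is shown by a subscript. A point $x\in U_j$ is \emph{good} at level $j\ge j_*$ if $a_j(x)\le\e$. Let $\mathrm{Ex}_j$ be the set of points of $U_j$ that are not good. Then
\begin{equation}\label{exc}
\sum_{j\ge j_*}\mu(\mathrm{Ex}_j)\le C\e^{-2}.
\end{equation}

\begin{lemma}\label{good}
If $\e$ is small enough and $x$ is good at level $j$, then the following hold.
\begin{enumerate}[\normalfont (i)]
\item $\rho\le\sigma r_j$ on $B(x,3Rr_j)$.
\item All cubes $J$ that meet $B(x,2Rr_j)$ and have level $i$ with $|i-j|\le n$ lie in one regime $\mathcal S(T)$. This regime has a chart, and $|\tau_J-\tau_j(x)|\le C_{|i-j|}\,a_j(x)$.
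\item $B(x,2Rr_j)\subset T$, and $r_j/r_l\le Ca_j(x)$, where $l$ is the level of $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $\rho$ is $1$-Lipschitz and $G_j\ge\rho/r_j$ on $B(x,4Rr_j)$.

Let $J,J'\in\D_j$ meet $B(x,2Rr_j)$. Every point of $J$ is within $8Rr_j$ of the complement of each ancestor of $J$ that does not contain $J'$. So the values of $\omega_i$ on these ancestors add up to at most $\inf_JD_j\le Ca_j(x)<1$. In particular none of them is a top, and so none has level $0$. The same holds with $J$ and $J'$ exchanged. Thus $J$ and $J'$ lie in the regime of their nearest common ancestor, and $|\tau_J-\tau_{J'}|\le Ca_j(x)$. The first sum in $D_j$ handles the other levels in the same way. The regime has a chart by (i) and Lemma \ref{nondeg}, since we may take $\sigma\le\e_0$.

Finally, $D_j\ge r_j/r_l$ on $J_j(x)$. If $B(x,2Rr_j)\not\subset T$, then $D_j\ge1$ there. This gives (iii).
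\end{proof}

\subsection{Approximate invariance}
Let $x$ be good at level $j$, and let $\tau=\tau_j(x)$. Write $Z_w$ for the left-invariant vector field with value $\tau_w$ at $0$. A measurable set $\Omega\subset B(x,Rr_j)$ is \emph{$t$-isolated} if $B(y,r_j/2)\subset\Omega$ whenever $y\in\Omega$ and $\|N_j(x,y)\|\le t+1$. Put
$$\la\Phi\ra_\Omega=\int_\Omega\Phi(N_j(x,y))\,d\mu_j(y).$$

\begin{prop}\label{invariance}
If $t\le R$ and $\Omega$ is $t$-isolated, then for every word $w$ and every $\Phi\in C_c^\infty(B(0,t))$,
$$|\la Z_w\Phi\ra_\Omega|\le Ca_j(x)\|\Phi\|_{C^{s+1}}.$$
\end{prop}

\begin{proof}
Expanding the commutators writes $Z_w\Phi$ as $\sum_\lambda Z_\lambda\Phi_\lambda$, where $\Phi_\lambda$ involves at most $s-1$ derivatives of $\Phi$. So it suffices to treat a single letter $\lambda$, assuming $\|\Phi\|_{C^2}\le1$.

Let $b=b_T^\lambda$ and $v=b(\phi)$, and let $h,H$ be as in Lemma \ref{chain}. If $y\in\Omega$ and $Eh(y)$ or $EH(y)$ is non-zero, then $\|N_j(x,y)\|\le t+C\sigma\le t+1$. Hence $h_0=\mathbf 1_\Omega Eh$ and $H_0=\mathbf 1_\Omega EH$ are $C/r_j$-Lipschitz on $X$, and they are supported in $T$. By Lemma \ref{chain} and the definition of $G_j$,
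$$\la Z_\lambda\Phi\ra_\Omega=\int_\Omega\tau^\lambda\cdot H\,d\mu_j=r_j\int b(h_0)\,d\mu_j+\int(\tau^\lambda-v)\cdot H_0\,d\mu_j+O(a_j(x)).$$
The first term on the right is $O(a_j(x))$, by admissibility on $T$ and Lemma \ref{good}(iii).

For the second term, martingale convergence gives the following expansion in $L^1$ on each cube of level $j$ that meets $\Omega$:
$$v-\tau^\lambda=(\tau_j^\lambda(\cdot)-\tau^\lambda)+\sum_I\Delta_I^\lambda+\sum_J(v-v_J)\mathbf 1_J.$$
Here $I$ runs over the subcubes in $\mathcal S(T)$, $J$ runs over the maximal tops strictly below level $j$, and $v_J$ is the mean of $v$ on $J$. The first term is $O(a_j(x))$ by Lemma \ref{good}(ii).

Each other term has mean zero on a cube of some level $i\ge j$, where $H_0$ oscillates by at most $C2^{j-i}$. Its $L^1$ norm is at most $C\int_I\omega_{i+1}\,d\mu$ or $C\int_J\omega_i\,d\mu$, respectively. So these terms contribute at most
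$$C\sum_{i\ge j}2^{j-i}\int_{B(x,2Rr_j)}\omega_i\,d\mu_j\le Ca_j(x).\qedhere$$
\end{proof}

\section{Flatness of regular mappings}\label{flatsec}

We now show that, near a good point, the image of $\mu$ is close to a multiple of Lebesgue measure on a graded subspace of $\G$. This subspace need not be a subgroup, and the coordinates below are chosen so that this does no harm.

\subsection{Coordinates}
Fix a chart, and let $Q'=\sum_{w\in W}|w|\ge Q$. The dilation $\delta_t$ multiplies Lebesgue measure $du$ on $\fh$ by $t^{Q'}$. For $\tau$ in the chart, let
$$\iota_\tau\colon\fh\to\operatorname{span}\{\tau_w:w\in W\}$$
be the linear map with $P\iota_\tau=\mathrm{id}$. It preserves layers and depends smoothly on $\tau$. For all $g,g'\in\G$,
\begin{equation}\label{tri}
u\mapsto P(g\,\iota_\tau(\pm u)\,g')\quad\text{is a triangular map of }\fh.
\end{equation}
Likewise $(\nu,u)\mapsto\nu\cdot\iota_\tau(u)$, from $\fn\times\fh$ to $\G$, is a linear isomorphism followed by a triangular map. It has constant Jacobian and commutes with dilations. Its inverse gives polynomial coordinates $\nu=\nu_\tau(g)$ and $u=u_\tau(g)$ on $\G$. We often drop the subscript $\tau$.

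By homogeneity, $\|\iota(u(g))\|\le C\|g\|$. If $P(g_1g)=0$, then $g_1\nu(g)\in\fn\cdot\iota(-u(g))$. Therefore
\begin{equation}\label{support}
P(g_1g)=0\ \Longrightarrow\ u(g)=-u(g_1\nu(g))\ \text{ and }\ \|g\|\le C(\|g_1\|+\|\nu(g)\|).
\end{equation}

Fix orthonormal coordinates $u_a$ on $\fh$, adapted to the layers. In the setting of Proposition \ref{invariance}, we also have
\begin{equation}\label{du}
|\la\partial_{u_a}\Phi\ra_\Omega|\le Ca_j(x)\|\Phi\|_{C^{s+1}}.
\end{equation}
Indeed, the formula for the differential of the exponential map gives $\partial_{u_a}=\sum_wc_wZ_w$. Here the sum is over all words, and the $c_w$ are polynomials in $u$ with bounded coefficients. The fields $\partial_{u_a}$ and $Z_w$ all preserve Haar measure, so $\sum_wZ_wc_w=0$. Hence $\partial_{u_a}\Phi=\sum_wZ_w(c_w\Phi)$, and Proposition \ref{invariance} applies.

\subsection{Sheets}\label{sheets}
Let $\mathcal C=\{u\in\fh:\max_a|u_a|<K_0\}$. Choose $K_0\ge1$ and then $K$ so that, for all charts and all $\tau$ in them,
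$$\overline B(0,C_X+10)\subset\mathcal B_\tau:=\{\nu\cdot\iota_\tau(u):|\nu|<K_0,\ u\in\mathcal C\}\subset B(0,K/4).$$
For $x\in U_j$, let $S_j(x)=\{y\in U_j:\|N_j(x,y)\|\le K\}$. The \emph{sheet} $\Omega_j(x)$ is the set of points that can be reached from $x$ by a chain in $S_j(x)$ with steps shorter than $r_j$. The relation $y\in\Omega_j(x)$ is analytic, hence measurable. If $x\in U_{j+1}$, then $\Omega_{j+1}(x)\subset\Omega_j(x)$.

By regularity, $S_j(x)$ is covered by $C_0$ balls of radius $(K+2)r_j$. Therefore
$$\Omega_j(x)\subset B(x,K'r_j),\qquad K'=C_0(2K+5).$$
Let $j_0$ be the least integer with $2^{j_0}\ge4K'$. We now fix
$$R=2^{j_0}K',\qquad L=32K',$$
and we take $n\ge j_0$.

Let $x$ be good at level $j$. It follows from the definitions and Lemma \ref{good}(i) that the three sets
\begin{equation}\label{three}
\Omega_j(x),\qquad\Omega_{j+1}(x),\qquad\Omega_j(x)\setminus\Omega_{j+1}(x)
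\end{equation}
are $K/4$-isolated, and that $\Omega_{j-j_0}(x)$ is $2^{j_0}K/4$-isolated. At a good point we always use the chart of its regime and $\tau=\tau_j(x)$.

\begin{lemma}\label{flat}
If $\e$ is small enough and $x$ is good at level $j$, then $Q'=Q$ and
$$\|\nu(N_j(x,y))\|\le\sigma\qquad\text{for all }y\in B(x,4K'r_j).$$
\end{lemma}

\begin{proof}
Consider a sequence of counterexamples with $\e\to0$. We may assume that the chart is fixed and that $\tau$ converges. By Lemma \ref{good}(i), $\rho/r_j\to0$ uniformly on $B(x,3Rr_j)$.

Put $i=j-j_0$, and push $\mu_i|_{\Omega_i(x)}$ forward by $N_i(x,\cdot)$. These measures have bounded mass, so a subsequence converges weakly to a measure $m$ on $\G$. We use the limiting coordinates. By \eqref{du}, applied after a dilation, $\partial_{u_a}m=0$ in $\mathcal B_\tau$ for all $a$. Hence $m=\bar m\times du$ in $\mathcal B_\tau$, for a finite measure $\bar m$ on $\fn$.

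Join $x$ to the given point $y\in B(x,r_i)$ by a curve of length at most $C_Xr_i$. The $r_i/2$-neighborhood of this curve lies in $\Omega_i(x)$. Along a subsequence, the images of these curves under $N_i(x,\cdot)$ converge to a curve $\Gamma\subset\overline B(0,C_X)$ that starts at $0$. By Ahlfors regularity, $m(\overline B(g,t))\ge ct^Q$ for $g\in\Gamma$ and $t<1/2$.

For each fixed $\nu$, the set of $u$ with $\nu\cdot\iota(u)\in\overline B(g,t)$ has measure at most $Ct^{Q'}$. This follows from \eqref{tri}, since $P(g^{-1}\nu\,\iota(u))\in P(\overline B(0,t))$ for such $u$. Therefore
$$\bar m\big(\nu(\overline B(g,t))\big)\ge ct^{Q-Q'}.$$
Letting $t\to0$ shows that $Q'=Q$, and that $\nu(g)$ is an atom of $\bar m$ of mass at least $c$. So $\nu$ takes finitely many values on the connected set $\Gamma$, and thus vanishes on it. It follows that $\nu(N_j(x,y))\to0$, which is a contradiction.
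\end{proof}

At a good point put
$$\gamma_j(x)=a_j(x)+\int_{B(x,K'r_j)}|\nu(N_j(x,y))|\,d\mu_j(y).$$
By Lemma \ref{flat}, $\gamma_j(x)\le C\sigma$. We abbreviate this quantity to $\gamma$.

\subsection{Equidistribution}
Let $t_0>0$ be a small multiple of $1/L$, to be fixed in Lemma \ref{flux} in terms of $L$ and the constant in \eqref{support}. For each chart, fix a smooth even function $k\ge0$ on $\fh$ with $k(0)>0$ and $\int k\,du=1$. We require that $\|\iota_\tau(u)\|\le t_0$ on its support, for all $\tau$ in the chart.

Let $\|\cdot\|_*$ be the $C^{s+1}$ norm on a fixed Euclidean ball containing $g$ and $\iota_\tau(u_\tau(g))$ for all $\|g\|\le K$. A \emph{test function} is a smooth function $\Phi$ on $\G$ such that $\Phi\circ\iota$ has compact support in $\mathcal C$.

\begin{lemma}\label{equi}
Let $x$ be good at level $j$, let $\Omega$ be one of the sets \eqref{three}, and put $\vartheta_\Omega=\la k(u)\ra_\Omega$. For $\varphi\in C_c^\infty(\mathcal C)$ and $\psi\in\{1,\nu\}$,
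\begin{equation}\label{equi1}
\Big|\la\psi\,\varphi(u)\ra_\Omega-\la\psi\,k(u)\ra_\Omega\int\varphi\,du\Big|\le Ca_j(x)\|\varphi\|_{C^{s+1}}.
\end{equation}
For every test function $\Phi$,
\begin{equation}\label{equi2}
\Big|\la\Phi\ra_\Omega-\vartheta_\Omega\int\Phi(\iota(u))\,du\Big|\le C\gamma\|\Phi\|_*.
\end{equation}
\end{lemma}

\begin{proof}
Integrating one variable at a time, write $\varphi-k\int\varphi=\sum_a\partial_{u_a}\varphi_a$, with $\varphi_a\in C_c^\infty(\mathcal C)$ and $\|\varphi_a\|_{C^{s+1}}\le C\|\varphi\|_{C^{s+1}}$. Let $\chi$ be a cutoff on $\fn$, equal to $1$ for $|\nu|\le1/2$ and supported in $\{|\nu|<1\}$. By Lemma \ref{flat}, $\chi(\nu)=1$ near the image of $\Omega$. Applying \eqref{du} to $\chi(\nu)\psi\varphi_a(u)$ gives \eqref{equi1}.

For \eqref{equi2}, take $\varphi=\Phi\circ\iota$ and $\psi=1$, and note that $|\Phi(g)-\varphi(u(g))|\le C\|\Phi\|_*|\nu(g)|$ when $\|g\|\le K$.
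\end{proof}

When $\Omega=\Omega_j(x)$ we write simply $\la\cdot\ra$ and $\vartheta$. Since $k(0)>0$ and $B(x,r_j)\subset\Omega_j(x)$, we have $c\le\vartheta\le C$.

The next lemma says that $\iota(\fh)$ is a subgroup up to errors of size $\gamma$.

\begin{lemma}\label{defect}
Let $x$ be good. For all words $w$, and for $g\in\G$ and $u'\in\fh$ in a fixed bounded set,
\begin{align}
|Z_w\nu(g)|&\le C(\gamma+|\nu(g)|),\label{defect1}\\
|\nu(g\,\iota(u'))-\nu(g)|&\le C|u'|(\gamma+|\nu(g)|).\label{defect2}
\end{align}
\end{lemma}

\begin{proof}
Let $\varphi\in C_c^\infty(\mathcal C)$ have $C^{s+1}$ norm at most $1$. Proposition \ref{invariance}, applied to $\chi(\nu)\nu\varphi(u)$, shows that $\la\varphi(u)Z_w\nu\ra=O(\gamma)$. By \eqref{equi2} and the bound $\vartheta\ge c$,
$$\int\varphi(u)\,(Z_w\nu)(\iota(u))\,du=O(\gamma).$$
Now $(Z_w\nu)\circ\iota$ is a polynomial of bounded degree, and $\varphi$ is arbitrary. So its coefficients are $O(\gamma)$, which gives \eqref{defect1}.

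The vector $\iota(u')$ is a combination of the $\tau_w$ with coefficients $O(|u'|)$. So \eqref{defect2} follows from \eqref{defect1} and Gr\"onwall's inequality along the path $t\mapsto g\,\iota(tu')$, $0\le t\le1$.
\end{proof}

\section{A square function estimate}\label{squaresec}

Call a good point $x$ \emph{simple} at level $j$ if $B(x,5K'r_j)$ contains no collapsed pair $y,z$ with $d(y,z)\ge r_{j+n+1}$. Let $\mathrm{Br}_j$ be the set of good points that are not simple. If $x$ is simple, $y,z\in B(x,4K'r_j)$, and $2^{-n}\le t\le1$, then
\begin{equation}\label{inj}
\|N_j(y,z)\|<t/(2L)\ \Longrightarrow\ d(y,z)<tr_j.
\end{equation}
Indeed, otherwise $d(\bar y,\bar z)\ge tr_j/2$ for small $\sigma$, and $\bar y,\bar z$ would be a forbidden pair.

The main result of this section is the following.

\begin{prop}\label{square}
If $n$ is large enough, depending only on $C_0$ and the data, then for every $j^*$,
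$$\sum_{j=j_*}^{j^*}\int_{U_j\setminus\mathrm{Ex}_j}\gamma_j^2\,d\mu\le C_{n,\e}+C\sigma^2\sum_{j=j_*}^{j^*}\mu(\mathrm{Br}_j).$$
\end{prop}

If $x\in U_j$ and the regime of $J_j(x)$ has a chart, put
$$\beta_j(x)=\int_{B(x,r_j)}|\nu_{\tau_j(x)}(N_j(x,y))|\,d\mu_j(y).$$
Otherwise put $\beta_j(x)=0$. These functions are bounded by $C$. By Lemma \ref{good}(ii) and homogeneity of $\nu$, at good points we have
\begin{equation}\label{gammabeta}
\beta_j\le\gamma_j\le C(a_j+\beta_{j-j_0}).
\end{equation}
The point is that on a single sheet, flatness improves as the scale increases.

\begin{lemma}\label{contraction}
If $x$ is simple at level $j$, then
$$\beta_j(x)\le C2^{-n}\Big(\gamma_j(x)+\beta_{j+n}(x)+\int_{B(x,r_j)}\beta_{j+n}\,d\mu_j\Big)+C_na_j(x).$$
\end{lemma}

\begin{proof}
Write $\nu_y$ and $u_y$ for the coordinates of $N_j(x,y)$, and let $\bar\nu=\la\nu\,k(u)\ra/\vartheta$. Fix a smooth function $\zeta\colon\G\to[0,1]$, equal to $1$ on $\overline B(0,1)$ and supported in $B(0,2)$. Let $t=2^{-n}/(8L)$. For $y\in B(x,r_j)$ define
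$$\varphi_y(u)=\zeta\big(\delta_{1/t}(\iota(u_y)^{-1}\iota(u))\big).$$
This function lies in $C_c^\infty(\mathcal C)$ and has $C^{s+1}$ norm at most $C_n$. So \eqref{equi1} gives
$$|\la(\nu-\bar\nu)\varphi_y(u)\ra|\le C_na_j(x).$$

By Lemma \ref{flat}, if $\sigma$ is small then $N_j(x,z)$ is within distance $t/4$ of $\iota(u_z)$ for all $z\in\Omega_j(x)$. Hence $\varphi_y(u_z)=1$ for $z\in B(y,tr_j/4)$, and so $\la\varphi_y(u)\ra\ge c2^{-nQ}$. On the other hand, if $z\in\Omega_j(x)$ and $\varphi_y(u_z)\ne0$, then $\|N_j(y,z)\|<4t$. By \eqref{inj}, this forces $z\in B(y,r_{j+n})$. Combining these facts,
\begin{equation}\label{localavg}
|\nu_y-\bar\nu|\le C\int_{B(y,r_{j+n})}|\nu_z-\nu_y|\,d\mu_{j+n}(z)+C_na_j(x).
\end{equation}

For $z\in B(y,r_{j+n})$, the element $g=N_{j+n}(y,z)$ has $\|g\|\le2$. We have
$$N_j(x,z)=N_j(x,y)\,\nu'\,\iota(u'),\qquad\nu'=\delta_{2^{-n}}\nu(g),\quad u'=\delta_{2^{-n}}u(g).$$
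Here $|\nu'|\le2^{-n}|\nu(g)|$ and $|u'|\le C2^{-n}$. Deleting the factor $\nu'$ changes the $\nu$-coordinate of the product by at most $C|\nu'|$. So \eqref{defect2} gives
$$|\nu_z-\nu_y|\le C2^{-n}\big(|\nu(g)|+\gamma+|\nu_y|\big).$$
By Lemma \ref{good}(ii), replacing $\tau$ by $\tau_{j+n}(y)$ changes $\nu(g)$ by at most $C_na_j(x)$. Therefore \eqref{localavg} becomes
$$|\nu_y-\bar\nu|\le C2^{-n}\big(\beta_{j+n}(y)+\gamma+|\nu_y|\big)+C_na_j(x).$$
Taking $y=x$, where $\nu_x=0$, bounds $|\bar\nu|$. Integrating over $y\in B(x,r_j)$ then proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{square}]
Let $\Sigma=\sum_{j=j_*}^{j^*}\|\beta_j\|_{L^2}^2$, which is finite. On simple points use Lemma \ref{contraction} and \eqref{gammabeta}. On $\mathrm{Br}_j$ use $\beta_j\le C\sigma$, and on $\mathrm{Ex}_j$ use $\beta_j\le C$. Each $\|\beta_j\|_{L^2}$ is bounded, so shifting the index by $j_0$ or $n$ costs at most $C_n$. With Lemma \ref{asum} and \eqref{exc}, we obtain
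$$\Sigma\le C4^{-n}\Sigma+C_{n,\e}+C\sigma^2\sum_{j=j_*}^{j^*}\mu(\mathrm{Br}_j).$$
The constant $C$ does not depend on $n$. Fix $n$ with $C4^{-n}\le1/2$, absorb the first term, and apply \eqref{gammabeta} once more.
\end{proof}

\section{Densities and collapsed pairs}\label{densitysec}

In this section we prove Proposition \ref{key}. We first construct a kernel that satisfies an exact refinement equation, whether or not $\iota_\tau(\fh)$ is a subgroup.

\begin{lemma}\label{kernel}
For each chart with $Q'=Q$ there is a function $\kappa_\tau(g)\ge0$, smooth in $(\tau,g)$, with the following properties. Write $\kappa_{\tau,g_0}(g)=2^Q\kappa_\tau(\delta_2(g_0^{-1}g))$.
\begin{enumerate}[\normalfont (i)]
\item $\kappa_\tau=\int\kappa_{\tau,\iota_\tau(u)}\,k(u)\,du$.
\item $\int\kappa_{\tau',g_0}(\iota_\tau(u))\,du=1$ for all $\tau,\tau'$ in the chart and all $g_0\in\G$.
\item If $\kappa_{\tau,g_0}(g)\ne0$, then $P(g_1g)=0$ for some $g_1$ with $\|g_1\|\le\|g_0\|+t_0$.
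\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf u_0,\mathbf u_1,\dots$ be independent random points of $\fh$ with density $k$, and put
$$\xi_\tau=\iota_\tau(\mathbf u_0)\,\delta_{1/2}(\iota_\tau(\mathbf u_1))\,\delta_{1/4}(\iota_\tau(\mathbf u_2))\cdots.$$
Then $\|\xi_\tau\|\le2t_0$. The $i$th factor and each of its derivatives in $\tau$ are $O(2^{-i})$. By induction on the layers, the product converges with all its derivatives in $\tau$, uniformly in the sample. Moreover $\xi_\tau=\iota_\tau(\mathbf u_0)\delta_{1/2}(\xi'_\tau)$, where $\xi_\tau'$ has the law of $\xi_\tau$ and is independent of $\mathbf u_0$.

Given $\xi'_\tau$, the point $P(\xi_\tau^{-1}g)$ is a triangular function of $\mathbf u_0$, by \eqref{tri}. Let $\Psi$ be the inverse function, which depends smoothly on $(\xi'_\tau,\tau,g)$. Then $P(\xi_\tau^{-1}g)$ has the density
$$\kappa_\tau(g;z)=\mathbb E\,k(\Psi(z)),\qquad z\in\fh,$$
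which is smooth in $(\tau,g,z)$. Put $\kappa_\tau(g)=\kappa_\tau(g;0)$. If $\kappa_\tau(g)\neq0$, then $P(\xi_\tau^{-1}g)=0$ for some sample. This gives (iii).

For (i), condition instead on $\mathbf u_0$ in the identity
$$P(\xi_\tau^{-1}g)=\delta_{1/2}P\big((\xi'_\tau)^{-1}\delta_2(\iota_\tau(\mathbf u_0)^{-1}g)\big),$$
and compare densities at $0$.

For (ii), let $\psi\in C_c(\fh)$ and $g\in\G$. By \eqref{tri},
$$\iint\kappa_{\tau'}(g\,\iota_\tau(u);z)\psi(z)\,dz\,du=\mathbb E\int\psi\big(P(\xi_{\tau'}^{-1}g\,\iota_\tau(u))\big)\,du=\int\psi\,dz.$$
The function $z\mapsto\int\kappa_{\tau'}(g\,\iota_\tau(u);z)\,du$ is continuous, because the support in $u$ is bounded when $z$ is. So it equals $1$ everywhere. Take $z=0$ and $g=\delta_2(g_0^{-1})$, and replace $u$ by $\delta_2u$.
\end{proof}

If $x\in U_j$ and the regime of $J_j(x)$ has a chart with $Q'=Q$, define the \emph{density}
$$\Theta_j(x)=\int_{\Omega_j(x)}\kappa_{\tau_j(x)}(N_j(x,y))\,d\mu_j(y).$$
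Otherwise put $\Theta_j(x)=0$. We have $0\le\Theta_j\le C$.

Let $x$ be good at level $j$, and let $\Omega$ be one of the sets \eqref{three}. For $\tau'$ in the chart and $\|g_0\|\le2$, put
$$\theta_\Omega(\tau',g_0)=\la\kappa_{\tau',g_0}\ra_\Omega.$$
By Lemma \ref{kernel}(iii) and \eqref{support}, $\kappa_{\tau',g_0}$ and its derivatives in $(\tau',g_0)$ are test functions. By Lemma \ref{kernel}(ii), the integral of $\kappa_{\tau',g_0}\circ\iota$ is $1$, and so the integrals of its derivatives are $0$. Hence \eqref{equi2} gives
\begin{equation}\label{theta}
\|\theta_\Omega-\vartheta_\Omega\|_{C^{s+1}}\le C\gamma.
\end{equation}
Write $\theta$ for $\theta_{\Omega_j(x)}$. By Lemma \ref{kernel}(i) and the definitions,
\begin{equation}\label{Thetas}
\Theta_j(x)=\int\theta(\tau,\iota(u))k(u)\,du,\qquad\Theta_{j+1}(x)=\theta_{\Omega_{j+1}(x)}(\tau_{j+1}(x),0).
\end{equation}

\subsection{Splitting of sheets}
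Fix $c_1>0$ such that $\mu_j(B(z,r_j/4))\ge c_1$ for all $z$ and $j$. Let $\mathrm{Sp}_j$ be the set of $x\in U_{j+1}$ such that
$$\mu_j\{y\in\Omega_j(x)\setminus\Omega_{j+1}(x):\|N_j(x,y)\|\le1\}\ge c_1.$$

\begin{lemma}\label{split}
For $l\ge1$ we have $\mu(Y_l)\le C\sum_{|j-l|\le C}\mu(\mathrm{Sp}_j)$.
\end{lemma}

\begin{proof}
Let $y,z$ be a collapsed pair of level $l$. Let $i$ be the least integer with $K'r_i\le r_l/4$, so that $r_l<8K'r_i$. Fix $x\in B(y,r_i/8)$. Since $L=32K'$,
$$d_{cc}(\bar f(x),f(z))\le2d(x,y)+r_l/L\le r_i/2.$$
Thus $z\in S_j(x)$ for all $j\le i$. Also $K'r_i<d(x,z)<r_{l-1}$, so $z$ lies in $\Omega_{l-1}(x)$ but not in $\Omega_i(x)$.

Choose $j\in[l-1,i)$ with $z\in\Omega_j(x)\setminus\Omega_{j+1}(x)$. On $B(z,r_j/4)$ we have $\|N_j(x,\cdot)\|\le1$, and this ball lies in $S_{j+1}(x)$. It therefore lies in $\Omega_j(x)\setminus\Omega_{j+1}(x)$, and $x\in\mathrm{Sp}_j$.

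We have shown that $B(y,cr_l)\subset\bigcup_{|j-l|\le C}\mathrm{Sp}_j$. Apply this to a maximal $r_l$-separated set of such points $y$.
\end{proof}

\begin{lemma}\label{drop}
If $x$ is good at level $j$, then
$$\Theta_j(x)^2-\Theta_{j+1}(x)^2\ge c\,\mathbf 1_{\mathrm{Sp}_j}(x)-C\sigma.$$
\end{lemma}

\begin{proof}
Let $\Omega'=\Omega_j(x)\setminus\Omega_{j+1}(x)$. By \eqref{theta} and \eqref{Thetas}, the left side is
$$\vartheta^2-(\vartheta-\vartheta_{\Omega'})^2+O(\gamma)\ge\vartheta_{\Omega'}^2-C\gamma.$$
Suppose $x\in\mathrm{Sp}_j$, and apply \eqref{equi2} to the bump function $\zeta$ from the proof of Lemma \ref{contraction}. This gives $c_1\le\la\zeta\ra_{\Omega'}\le C\vartheta_{\Omega'}+C\gamma$. Since $\gamma\le C\sigma$, the lemma follows.
\end{proof}

\subsection{Conservation on a single sheet}
At simple points, the error in Lemma \ref{drop} must be replaced by something summable. For $x$ simple at level $j$, define the \emph{flux}
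$$\Pi_j(x,x')=k(PN_j(x,x'))\,\big(\Theta_{j+1}(x')-\Theta_{j+1}(x)\big)\,\mathbf 1\{d(x,x')<r_j\}.$$
If $x$ and $x'$ are both simple and $d(x,x')<r_j$, then they use the same chart. Also $N_j(x',x)=-N_j(x,x')$, and $k$ is even. So for any two simple points,
\begin{equation}\label{antisym}
\Pi_j(x',x)=-\Pi_j(x,x').
\end{equation}

\begin{lemma}\label{flux}
If $x$ is simple at level $j$, then $|\Pi_j(x,\cdot)|\le C\gamma$ and
$$\Theta_j(x)^2-\Theta_{j+1}(x)^2=2\int\Pi_j(x,x')\,d\mu_j(x')+O(\gamma^2).$$
Moreover, $x\notin\mathrm{Sp}_j$.
\end{lemma}

\begin{proof}
Let $x'\in B(x,4K'r_j)$, and put $g_0=N_j(x,x')$. Suppose that $k(Pg_0)\ne0$, which includes the case $x'=x$. By Lemma \ref{flat}, $\|g_0\|\le2t_0$ when $\sigma$ is small. We claim that
\begin{equation}\label{recenter}
\Theta_{j+1}(x')=\theta(\tau_{j+1}(x'),g_0).
\end{equation}
Both sides are integrals of the function $\kappa_{\tau_{j+1}(x'),g_0}(N_j(x,\cdot))$ against $\mu_j$. The left side is taken over $\Omega_{j+1}(x')$, and the right side over $\Omega_j(x)$.

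If this function is non-zero at $y\in B(x,4K'r_j)$, then Lemma \ref{kernel}(iii), \eqref{support} and Lemma \ref{flat} give $\|N_j(x,y)\|\le C(3t_0+\sigma)$. Here $C\geq1$ is the constant in \eqref{support}, which does not depend on $t_0$. We fix $t_0$ so that $4Ct_0<1/(32L)$, and we take $\sigma\le t_0$. Then \eqref{inj} shows that $y$ and $x'$ both lie in $B(x,r_j/16)$. Both sheets contain this ball and are contained in $B(x,4K'r_j)$. This proves \eqref{recenter}.

By \eqref{theta}, the function $\theta$ is $C\gamma$-Lipschitz in its first variable. By Lemma \ref{good}(ii), $|\tau_{j+1}(x')-\tau|\le C\gamma$. Hence
\begin{equation}\label{second}
\Theta_{j+1}(x')=\theta(\tau,g_0)+O(\gamma^2)=\vartheta+O(\gamma).
\end{equation}
In particular $|\Pi_j(x,\cdot)|\le C\gamma$. Also, $\Theta_j(x)$ and $\Theta_{j+1}(x)$ both equal $\vartheta+O(\gamma)$. By Lemma \ref{drop}, it follows that $x\notin\mathrm{Sp}_j$ if $\sigma$ is small.

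Now consider the test function
$$\Phi(g)=(\theta(\tau,g)-\vartheta)\,k(Pg)\,\zeta(g).$$
By \eqref{theta}, $\|\Phi\|_*\le C\gamma$. By \eqref{Thetas}, $\int\Phi(\iota(u))\,du=\Theta_j(x)-\vartheta$. So \eqref{equi2} applies with a quadratic error:
$$\la\Phi\ra=\vartheta(\Theta_j(x)-\vartheta)+O(\gamma^2).$$
It also gives $\la k\circ P\ra=\vartheta+O(\gamma)$. We saw above that all points $x'$ contributing to these integrals, or to that of $\Pi_j(x,\cdot)$, lie in $B(x,r_j/16)$ and have $\zeta(g_0)=1$. Using \eqref{second}, we obtain
\begin{align*}
\int\Pi_j(x,x')\,d\mu_j(x')&=\la\Phi\ra+(\vartheta-\Theta_{j+1}(x))\la k\circ P\ra+O(\gamma^2)\\
&=\vartheta\,(\Theta_j(x)-\Theta_{j+1}(x))+O(\gamma^2).
\end{align*}
Since $\Theta_j(x)+\Theta_{j+1}(x)=2\vartheta+O(\gamma)$ and $\Theta_j(x)-\Theta_{j+1}(x)=O(\gamma)$, the lemma follows.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{key}}]
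Integrate $\Theta_j^2-\Theta_{j+1}^2$ over $U_j$, outside of which it vanishes. On $\mathrm{Ex}_j$ it is at least $-C$. On $\mathrm{Br}_j$ use Lemma \ref{drop}, and on the simple points use Lemma \ref{flux}.

By \eqref{antisym}, the flux between pairs of simple points integrates to zero. If $x$ is simple and $\Pi_j(x,x')\ne0$, then $x'\in U_j$. So the remaining flux is at most $C\sigma\mu(\mathrm{Br}_j\cup\mathrm{Ex}_j)$ in absolute value. Since no simple point lies in $\mathrm{Sp}_j$, we get
$$c\,\mu(\mathrm{Sp}_j)\le\int(\Theta_j^2-\Theta_{j+1}^2)\,d\mu+C\int_{U_j\setminus\mathrm{Ex}_j}\gamma_j^2\,d\mu+C\sigma\mu(\mathrm{Br}_j)+C\mu(\mathrm{Ex}_j).$$
Sum over $j_*\le j\le j^*$. The first term telescopes and is bounded. By Proposition \ref{square} and \eqref{exc},
$$\sum_{j=j_*}^{j^*}\mu(\mathrm{Sp}_j)\le C_{n,\e}+C\sigma\sum_{j=j_*}^{j^*}\mu(\mathrm{Br}_j).$$

The definition of simple points and the doubling property give
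$$\mu(\mathrm{Br}_j)\le C_n\sum_{|l-j|\le C_n}\mu(Y_l).$$
All of these sets have measure at most $C$, so shifting indices costs at most $C_n$. By Lemma \ref{split},
$$\sum_{j=j_*}^{j^*}\mu(\mathrm{Sp}_j)\le C_{n,\e}+C_n\sigma\sum_{j=j_*}^{j^*}\mu(\mathrm{Sp}_j).$$
The integer $n$ was fixed in Proposition \ref{square}, independently of $\sigma$ and $\e$. Choose $\sigma$ small enough for the preceding lemmas, and with $C_n\sigma\le1/2$. Then choose $\e$ as in Lemmas \ref{good} and \ref{flat}. Absorbing the last term and letting $j^*\to\infty$ gives $\sum_j\mu(\mathrm{Sp}_j)\le C$. A final application of Lemma \ref{split} completes the proof.
\end{proof}

\section{Bi-Lipschitz pieces for maps into Carnot groups}\label{piecesec}

We now deduce the theorems of the introduction.

\begin{proof}[\textbf{Proof of Theorem \ref{mainthm}}]
Rescale so that $r_0=1/2$. Extending $f$ by continuity, we may assume that its domain, which we now call $A_0$, is compact. Constants in this proof may depend on $\alpha$ where indicated.

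We first pass to a regular map. Define $\bar f$ using nearest points in $A_0$, and let $m$ be the push-forward of $\mu|_{B(x_0,3)}$ under $\bar f$. For a large number $t$, put
$$A=\{x\in A_0:m(B(f(x),r))\le tr^Q\text{ for all }r>0\}.$$
This set is compact. The $5r$-covering lemma gives $\HH^Q_\infty(f(A_0\setminus A))\le C/t$. Choose $t$ so that this is at most $\alpha r_0^Q/2$. If $A$ is empty, we are done.

Let $r\le1$, and consider an $r$-separated subset of $A\cap f^{-1}(B(g,r))$ containing a point $x$. The balls of radius $r/2$ around its points are disjoint, and $\bar f$ maps them into $B(f(x),3r)$. So there are at most $Ct$ of these points. For $r>1$, the doubling property suffices. Hence $f|_A$ is $C_0$-regular, with $C_0$ depending only on $\alpha$ and the data. Proposition \ref{key} applies to it.

Call $J\in\D_l$ \emph{marked} if it contains a point of a collapsed pair of level $l$. Such a cube lies in $Y_l$. So the number $\mathcal N(y)$ of marked cubes containing $y$ satisfies $\int\mathcal N\,d\mu\le C_\alpha$.

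Color each $\D_l$ with $C_2$ colors, so that distinct cubes at distance at most $r_l$ receive different colors. Here $C_2$ depends only on the data. For a sequence of colors $\mathbf c=(c_l)_{l\ge0}$, let $F_{\mathbf c}$ be the set of $y\in A$ such that $J_l(y)$ has color $c_l$ whenever it is marked. The points of a collapsed pair of level $l$ lie in marked cubes of $\D_l$ with different colors. So $F_{\mathbf c}$ contains no collapsed pair, and $f$ is $L$-bi-Lipschitz on it.

Choose $M$ sequences $\mathbf c$ independently, with independent uniform entries. A point $y$ with $\mathcal N(y)\le t'$ lies in each of the resulting sets with probability at least $C_2^{-t'}$. So the expected measure of the uncovered part of $A$ is at most
$$C_\alpha/t'+(1-C_2^{-t'})^M\mu(A).$$
Choose $t'$ and then $M\ge L$ so that this is at most $\alpha r_0^Q/2$, and fix an outcome that does no worse than the expectation. Since $f$ is $1$-Lipschitz, the image of the uncovered part has content at most $\alpha r_0^Q/2$.
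\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{regthm}}]
Fix a ball $B(x_0,r_0)$, where we may assume $r_0\le\diam X$. Replace $A$ by $A\cap\overline B(x_0,2r_0)$ and rescale so that $r_0=1/4$. We are then in the setting of subsection \ref{standing}.

If (i) fails at $(x,r)$, then $B(x,r)$ contains a collapsed pair at distance at least $\alpha r$. By Proposition \ref{key} and doubling, such pairs $(x,r)$ have total measure at most $C_\alpha$.

For (ii), choose $j$ with $2K'r_j\le r<4K'r_j$. We may discard the boundedly many levels $j<j_*$. By \eqref{exc}, it suffices to prove (ii) when $x$ is good at level $j$, with $\sigma$ and $\e$ as small as we like in terms of $\alpha$.

The vector $Z_w\nu(0)$ is the component of $\tau_w$ in $\fn$, taken along $\iota_\tau(\fh)$. By \eqref{defect1}, it is $O(\sigma)$ for every word $w$. The chart is compact, so for small $\sigma$ the tuple $\tau$ is as close as we like to a tuple $\tau^*$ in the chart for which all these components vanish. Then $\H=\iota_{\tau^*}(\fh)$ is the span of all the $\tau_w^*$. It is therefore a Carnot subgroup, and its dimension is $Q'=Q$.

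Lemma \ref{flat} gives the first inclusion in (ii). For the second, apply \eqref{equi2} to bump functions of a small fixed radius, centered at points of $\iota_\tau(\fh)\cap B(0,2)$. Since $\vartheta\ge c$ and $\gamma\le C\sigma$, for small $\sigma$ the support of each of them contains a point $N_j(x,y)$ with $y\in\Omega_j(x)$. We have $\bar y\in A\cap B(x,r)$ and $r/L<r_j$, so the second inclusion follows.
\end{proof}

\end{document}
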